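# Local symmetries of non-linearisable holomorphic maps are global

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the analytic centraliser of $e^{2\pi i\alpha}z+z^2$ at $0$ is trivial for every non-Brjuno $\alpha$, and that every diffeomorphism in the Arnold family is either analytically linearisable or has trivial centraliser. More generally, at a Cremer or parabolic point of a rational map of degree $d$, the iterates have index at most $2d-2$ in the centraliser. Local conjugacies between rational maps at such points are algebraic, and the germ determines the map up to finitely many choices. The same method answers a question of Eremenko on a problem of Fatou: an analytic Jordan curve that a rational map sends homeomorphically onto itself is a round circle or lies in a rotation domain.

## 1. Introduction

We write $f^n$ for iterates and $J(f)$ for the Julia set, and often omit the composition sign. Rational maps regarded as dynamical systems have degree at least two.

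### 1.1. Centralisers

If $f(p)=p$ and $f'(p)\neq0$, let $\operatorname{Cent}(f,p)$ be the group of invertible holomorphic germs that fix $p$ and commute with $f$. For an orientation-preserving analytic circle diffeomorphism $f$, let $\operatorname{Cent}(f)$ be its centraliser among such diffeomorphisms. The centraliser is *trivial* if it equals $\langle f\rangle=\{f^n:n\in\mathbb Z\}$.

Linearisable maps have uncountable centralisers. The non-linearisable indifferent fixed points of a rational or non-affine entire map are its parabolic and Cremer points, and they lie in the Julia set. By the theorems of Brjuno and Yoccoz [Yo], $Q_\alpha(z)=e^{2\pi i\alpha}z+z^2$ is linearisable at $0$ exactly when $\alpha$ is a Brjuno irrational.

Pérez-Marco [PM] constructed non-linearisable germs and circle diffeomorphisms with uncountable centralisers. Avila, Cheraghi and Eliad [ACE] gave the first analytic examples with irrational rotation number and trivial centraliser. They proved triviality for $Q_\alpha$ with $\alpha$ rational, and for Arnold maps with a parabolic cycle. Successive perturbations then gave a dense set of irrational rotation numbers in each family. To my knowledge these are the best previous results, and even countability of $\operatorname{Cent}(Q_\alpha,0)$ was not known for all non-Brjuno $\alpha$.

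Let $N(f)$ be the number of grand orbits containing a non-preperiodic critical point. Let $N(f,p)$ be the number of these whose forward orbits accumulate at $p$.

**Theorem A.** *Let $p$ be a Cremer or parabolic fixed point of a rational map $f$ of degree $d$. Then*
$$[\operatorname{Cent}(f,p):\langle f\rangle]\le N(f,p).$$
*Thus the index is at most $2d-2$, and at most $d-1$ for a polynomial. In particular, $\operatorname{Cent}(Q_\alpha,0)$ is trivial if and only if $\alpha\in\mathbb R$ is not a Brjuno irrational.*

**Theorem B.** *Let $n\ge1$. Let $f$ be an orientation-preserving circle diffeomorphism which is either*

* (T) *of the form $x+P(x)$ on $\mathbb R/\mathbb Z$, with $P$ a real trigonometric polynomial of degree $n$, or*
* (R) *the restriction to the unit circle of a rational map of degree $n+1$.*

*If $f$ is not analytically conjugate to a rotation, then $[\operatorname{Cent}(f):\langle f\rangle]\le n$.*

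*In particular, for all $a\in\mathbb R$ and $0<b<1/(2\pi)$, the Arnold map $x+a+b\sin 2\pi x$ is either analytically conjugate to a rotation or has trivial centraliser.*

The bound $d-1$ is attained by the Cremer polynomials $\lambda z+z^d$. The bound $n$ is attained by $x+b\sin 2\pi nx$ for small $b>0$.

**Theorem C.** *The centraliser of an entire function at a non-linearisable indifferent fixed point is countable. So is the centraliser of a non-linearisable circle diffeomorphism that extends to a holomorphic self-map of $\mathbb C/\mathbb Z$.*

Hence none of Pérez-Marco's examples with uncountable centraliser is analytically conjugate to an entire map.

### 1.2. Local conjugacies

Buff and Epstein [BE] extended semiconjugacies that are given on a whole Julia set. Inou [I] proved that rational maps with analytically conjugate polynomial-like restrictions are quotients of a common rational map. The next theorem needs no expansion, and applies to a single Cremer point.

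**Theorem D.** *Let $f_1,\dots,f_m$ be rational maps, none of them Lattès. Let $K$ be a compact connected set with $f_1(K)\subset K$, which meets $J(f_1)$ and is not a single repelling fixed point. Let $h_1=\mathrm{id},h_2,\dots,h_m$ be non-constant meromorphic functions on a connected open set $U\supset K$, with $h_if_1=f_ih_i$ near $K$.*

*Then there are rational functions $F,\pi_1,\dots,\pi_m$ and a univalent map $\iota:U\to\hat{\mathbb C}$ such that*
$$\pi_iF=f_i\pi_i,\qquad h_i=\pi_i\iota,\qquad F\iota=\iota f_1\ \text{ near }K.\tag{1}$$
*In particular, each $h_i$ is algebraic and all the $f_i$ have the same degree.*

The conclusion fails at repelling, attracting and Siegel fixed points, since there maps of different degrees can be locally conjugate.

**Theorem E.** *Up to Möbius conjugacy, only finitely many rational maps have a fixed point at which their germ is analytically conjugate to a given Cremer or parabolic germ. If the germ is that of a non-linearisable $Q_\alpha$ at $0$, the only such map is $Q_\alpha$.*

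### 1.3. Invariant curves

An *analytic Jordan curve* is a compact connected real-analytic one-dimensional submanifold of $\hat{\mathbb C}$. Fatou ended his memoir on iteration by proposing the study of analytic curves invariant under rational maps.

Eremenko [E2] proved that, for non-Lattès $f$, an invariant analytic Jordan curve $\gamma$ is algebraic if it contains a repelling periodic point, $f|_\gamma$ is not a homeomorphism, and a further hypothesis holds. He asked whether a non-circular $\gamma$ that is mapped homeomorphically onto itself can meet the Julia set. Müller [Mü] excluded such curves in an algebraic special case, and Sun [S] studies curves assumed to arise from rational semiconjugacies. Yang [Ya] constructed $C^\infty$ examples, called smooth degenerate Herman rings, and left the analytic question open.

**Theorem F.** *Let $f$ be a rational map and $\gamma$ an analytic Jordan curve with $f(\gamma)\subset\gamma$ and $\gamma\cap J(f)\ne\emptyset$.*

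1. *If $f$ is not Lattès, there are $F\in\mathbb R(z)$ and $R\in\mathbb C(z)$ with $RF=fR$, such that $R$ maps $\hat{\mathbb R}=\mathbb R\cup\{\infty\}$ diffeomorphically onto $\gamma$. In particular, $\gamma$ is algebraic.*
2. *If $f|_\gamma$ is injective, then $\gamma$ is a round circle.*

So there are no analytic degenerate Herman rings. The exception in (1) is necessary [E2, Example 2]. A curve with $f(\gamma)=\gamma$ that misses $J(f)$ lies in a Siegel disc or Herman ring, by the classification of invariant Fatou components.

### 1.4. Method and quoted results

We continue the graph of a local conjugacy analytically, and obtain a Riemann surface with a holomorphic self-map. Surfaces of this kind were used by Inou [I] and Eremenko [E2]. Our starting point is that non-linearisability alone prevents this surface from being hyperbolic. We then continue several symmetries at once and apply the pigeonhole principle to critical orbits.

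Besides textbook complex dynamics [M1] and Nevanlinna theory [H], we use the following results.

**(Q1)** (Clunie [Cl].) If $u$ is transcendental meromorphic and $F$ is transcendental entire, then $\limsup_{r\to\infty}T(r,uF)/T(r,u)=\infty$.

**(Q2)** (Eremenko [E1]; another proof is in [BE].) Let $S$ be $\mathbb C$ or $\mathbb C^*$, and let $F,f$ be rational maps of degree at least two with $F(S)\subset S$. If a transcendental meromorphic function $u$ on $S$ satisfies $uF=fu$, then $f$ is Lattès.

**(Q3)** (Fatou, Mañé; see [M1, Ma].) If $p$ is a parabolic or Cremer fixed point of a rational map $F$, then $N(F,p)\ge1$.

**(Q4)** (See [M2].) Call $f$ *special* if it is a Lattès map, that is, a quotient of a torus endomorphism, or if it is conjugate to $z^{\pm d}$ or $\pm T_d$. Here $T_d(t+1/t)=t^d+t^{-d}$. Rational quotients of $z^{\pm d}$ are special, and special maps have no indifferent cycles. A special map multiplies lengths by a constant greater than $1$ in a flat metric with finitely many cone points. This metric is defined off the exceptional set, which is empty for Lattès maps.

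Consequently, if a special map sends an analytic Jordan curve injectively into itself, the curve has infinite length and so contains an exceptional point. In particular, the map is not Lattès.

**(Q5)** (Pakovich [P2].) If $B$ is a non-special rational map, then up to Möbius conjugacy only finitely many rational $A$ satisfy $AX=XB$ for some non-constant rational $X$.

**(Q6)** (Müller [Mü].) Let $u,v\in\mathbb C(z)$. If $v\circ u\in\mathbb R(z)$ is injective on $\hat{\mathbb R}$, then $\mu\circ u\in\mathbb R(z)$ for some Möbius map $\mu$.

**(Q7)** (See [Bar].) The Julia set of a non-constant, non-injective holomorphic self-map of $\mathbb C$ or $\mathbb C^*$ is non-empty and perfect, and repelling periodic points are dense in it.

## 2. The continuation surface

Let each of $X_1,\dots,X_m$ be $\hat{\mathbb C}$, $\mathbb C$ or $\mathbb C/\mathbb Z$. Let $f_i:X_i\to X_i$ be non-constant holomorphic maps. Put $\mathbf X=\prod X_i$ and $\mathbf f=f_1\times\dots\times f_m$.

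A *branch* is a germ at $0\in\mathbb C$ of an injective holomorphic map $\varphi$ into $\mathbf X$ with no constant coordinate, taken up to reparametrisation. Its *centre* is $\varphi(0)$. Equivalently, a branch is an irreducible germ of analytic curve on which no coordinate is constant.

We recall two facts from the local theory of analytic curves [Ch, §6].

* Every holomorphic germ $\psi$ into $\mathbf X$ with no constant coordinate factors as $\varphi\circ\theta$, with $\theta$ holomorphic and $\theta(0)=0$, for a unique branch $\varphi$. We denote this branch by $[\psi]$.
* Small representatives of two distinct branches with the same centre meet only at the centre.

It follows that the charts $t\mapsto[\varphi(t+\cdot)]$ make the set $\mathcal B$ of branches a Hausdorff one-dimensional complex manifold. The coordinates $\pi_i:\mathcal B\to X_i$ of the centre are holomorphic and nowhere locally constant.

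Define $F[\varphi]=[\mathbf f\circ\varphi]$. If $\mathbf f\circ\varphi=\tilde\varphi\circ\theta$ with $\tilde\varphi$ a branch, then $F$ is given by $\theta$ in the corresponding charts. So $F:\mathcal B\to\mathcal B$ is holomorphic, and $\pi_iF=f_i\pi_i$.

Now let $K\subset X_1$ be non-empty, compact and connected, with $f_1(K)\subset K$. Let $U\supset K$ be open and connected. Let $h_i:U\to X_i$ be non-constant holomorphic maps with $h_1=\mathrm{id}$ and $h_if_1=f_ih_i$ near $K$.

Let $\iota(z)$ be the branch of $(h_1,\dots,h_m)$ at $z$. Then $\iota:U\to\mathcal B$ is an open embedding and the identities (1) hold. Let $S$ be the component of $\mathcal B$ containing $\iota(U)$. Since $F(\iota K)\subset\iota K$, we have $F(S)\subset S$. We call $S$ the *continuation surface*, and restrict $F$ and the $\pi_i$ to it.

**Lemma 2.1.** *Suppose that $K$ meets $J(f_1)$ and is not a single repelling fixed point. Then $S$ is a sphere, plane, cylinder or torus. If $S$ is a plane or cylinder, then $F$ is not an automorphism.*

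*Proof.* We claim that $F$ is not $1$-Lipschitz for any conformal metric on $S$. Otherwise, a small metric neighbourhood $V$ of $\iota K$ satisfies $F(V)\subset V$. We may take $V$ relatively compact in $\iota(U)$, and so small that $F\iota=\iota f_1$ on $\iota^{-1}(V)$. The iterates $f_1^n=\pi_1F^n\iota$ are then equicontinuous on $\iota^{-1}(V)$. This contradicts $K\cap J(f_1)\ne\emptyset$.

By the Schwarz–Pick lemma, $S$ is therefore not hyperbolic. Automorphisms of the cylinder are flat isometries, so they are also excluded. If $S=\mathbb C$ and $F(z)=az+b$, the claim gives $|a|>1$. Then the compact forward-invariant set $\iota K$ is the repelling fixed point of $F$, contrary to hypothesis. ∎

### Proof of Theorem D

It suffices to show that $S$ is a sphere. It is not a torus, because $f_1$ is not Lattès.

First note that if $G$ is entire, $u$ is non-constant and meromorphic on $\mathbb C$, and $uG=f_1u$, then $G$ is a polynomial. This is clear if $u$ is rational. Otherwise it follows from (Q1), since $T(r,f_1u)=(\deg f_1)T(r,u)+O(1)$.

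If $S=\mathbb C$, this shows that $F$ is a polynomial. If $S=\mathbb C^*$, apply it to $u=\pi_1\circ\exp$ and a lift $G$ of $F$. Then $G$ is a polynomial with periodic derivative, so $F(z)=cz^k$. In both cases $F$ is rational, and it has degree at least two by Lemma 2.1.

By (Q2), every $\pi_i$ is then rational. The germ of $(\pi_1,\dots,\pi_m)$ at $\infty$ defines a branch, which is the limit in $\mathcal B$ of $w\in S$ as $w\to\infty$. This is impossible, because $S$ is closed in $\mathcal B$. Hence $S=\hat{\mathbb C}$. ∎

In this situation we also have
$$\mathbb C(\pi_1,\dots,\pi_m)=\mathbb C(z).\tag{2}$$
Otherwise, by Lüroth's theorem, all the $\pi_i$ would factor through a rational function $u$ of degree at least two. Distinct points of a generic fibre of $u$ would then be the same branch.

## 3. Centralisers at Cremer and parabolic points

**Lemma 3.1.** *Suppose $\pi_iF=f\pi_i$ for $1\le i\le m$. Let $c$ be a critical point of $F$, and suppose $c=F^k(z)$, where $z$ is not a critical point of any $\pi_i$. Then for each $i$ there are a critical point $c_i$ of $f$ and an integer $0\le a_i\le k$ with $\pi_i(c)=f^{a_i}(c_i)$.*

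*Proof.* The map $f^{k+1}\pi_i=\pi_iF^{k+1}$ is critical at $z$, while $\pi_i$ is not. So $c_i=f^j\pi_i(z)$ is critical for $f$ for some $0\le j\le k$. Take $a_i=k-j$. ∎

### Proof of Theorem A

Suppose that $g_1=\mathrm{id},g_2,\dots,g_m\in\operatorname{Cent}(f,p)$ lie in distinct cosets of $\langle f\rangle$, with $m>N(f,p)$. Since $f$ is not Lattès, Theorem D applies with $K=\{p\}$, $f_i=f$ and $h_i=g_i$.

The rational map $F$ has a Cremer or parabolic point at $\iota(p)$. By (Q3) it has a non-preperiodic critical point $c$ whose orbit accumulates at $\iota(p)$. The sets $F^{-k}(c)$ are non-empty and pairwise disjoint, and the $\pi_i$ have finitely many critical points. So Lemma 3.1 applies for large $k$.

Thus each $\pi_i(c)$ lies on a critical orbit of $f$. This orbit is infinite because $\pi_i$ is finite-to-one, and it accumulates at $\pi_i\iota(p)=p$. Since $m>N(f,p)$, two of the points $\pi_i(c)$ lie in the same grand orbit:
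$$f^a\pi_i(c)=f^b\pi_l(c),\qquad i\ne l,\quad a,b\ge0.$$
Applying iterates of $f$, we see that the rational functions $f^a\pi_i$ and $f^b\pi_l$ agree on the infinite $F$-orbit of $c$. Hence they are equal. Composing with $\iota$ gives $f^ag_i=f^bg_l$, a contradiction.

A polynomial has at most $d-1$ non-preperiodic critical points. The assertion about $Q_\alpha$ now follows from the Brjuno–Yoccoz theorem. ∎

## 4. The germ determines the map

Following Pakovich [P1], call a rational semiconjugacy $RF=fR$ *primitive* if $\mathbb C(R,F)=\mathbb C(z)$.

**Lemma 4.1.** *If $RF=fR$ is primitive, then $N(F)\ge(\deg R)\,N(f)$.*

*Proof.* The pair $(R,F)$ is injective outside a finite set. So $F$ maps $R^{-1}(t)$ bijectively onto $R^{-1}(f(t))$ for all but finitely many $t$. Passing to limits, it maps $R^{-1}(t)$ onto $R^{-1}(f(t))$ for every $t$.

Let $x$ be a non-preperiodic critical point of $f$. Choose $y=f^n(x)$ so that its forward orbit avoids the finitely many exceptional values of $t$ and the critical values of $R$.

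The $\deg R$ points of $R^{-1}(y)$ are non-preperiodic and lie in distinct grand orbits of $F$. Indeed, $F^aw=F^bw'$ for two such points gives $f^ay=f^by$. Hence $a=b$, and then $w=w'$.

Each $w\in R^{-1}(y)$ equals $F^n(z)$ for some $z\in R^{-1}(x)$. The map $RF^n=f^nR$ is critical at $z$, and $R$ is not critical at $w$. So $F^n$ is critical at $z$, and the grand orbit of $w$ contains a critical point. Distinct grand orbits of $f$ give distinct grand orbits of $F$. ∎

### Proof of Theorem E

Call a rational map a *model* if it realises the given germ, and assume that a model exists. By Theorem D all models have the same degree $d$. Their numbers $N(\cdot)$ therefore lie between $1$ and $2d-2$. Choose a model $B$ with $N(B)$ maximal.

Let $A$ be any model. Theorem D gives a model $F$ and rational functions $R,X$ with
$$RF=BR,\qquad XF=AX,$$
where $R$ is locally injective at the marked fixed point of $F$.

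Suppose $\mathbb C(R,F)=\mathbb C(u)$ with $\deg u>1$. Write $R=R_*u$ and $F=vu$, and set $F_*=uv$. Then
$$uF=F_*u,\qquad R_*F_*=BR_*,\qquad (Xv)F_*=A(Xv).$$
Since $u$ is locally injective at the marked point, $F_*$ is a model. We may thus replace $(F,R,X)$ by $(F_*,R_*,Xv)$, which lowers $\deg R$.

After finitely many steps the semiconjugacy $RF=BR$ is primitive. Lemma 4.1 and the maximality of $N(B)$ then give $\deg R=1$. So every model is a rational quotient of the non-special map $B$, and (Q5) gives finiteness.

Finally, let $A$ be a model of $Q_\alpha$, and take $RF=Q_\alpha R$ and $XF=AX$ from Theorem D. The finite set $R^{-1}(\infty)$ is completely invariant under $F$. Since $F$ is not conjugate to $z^{\pm2}$, this set is a single fixed point $w$, of local degree two. Comparing local degrees in $XF=AX$ shows that $X(w)$ is a fixed point of $A$ of local degree two. So $A$ is conjugate to a quadratic polynomial with a fixed point of multiplier $e^{2\pi i\alpha}$, and hence to $Q_\alpha$. ∎

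## 5. Circle diffeomorphisms

We begin with the classical averaging argument.

**Lemma 5.1.** *Let $g$ be an orientation-preserving analytic circle diffeomorphism. If its forward iterates extend to a normal family on a fixed complex neighbourhood of the circle, then $g$ is analytically conjugate to a rotation.*

*Proof.* Let $G$ be a lift to $\mathbb R$, with translation number $\rho$. By equicontinuity, the $G^j$ extend to a common strip and have uniformly bounded imaginary parts there. The periodic functions $G^j(z)-z-G^j(0)$ are therefore uniformly bounded on a thinner strip.

So a subsequence of
$$H_N=\frac1N\sum_{j<N}\big(G^j-G^j(0)\big)$$
converges to an analytic function $H$. It satisfies $H(z+1)=H(z)+1$ and $HG=H+\rho$. It is non-decreasing on $\mathbb R$, hence strictly increasing.

If $\rho$ is irrational, the zeros of $H'$ form a finite invariant subset of the circle, so there are none. If $\rho=r/q$, then $G^q=\mathrm{id}+r$, and $H_q$ is the required conjugacy. ∎

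### Proof of Theorem B

Let $X=\mathbb C/\mathbb Z$ in case (T), and $X=\hat{\mathbb C}$ in case (R). Let $\mathbb T\subset X$ be the circle and $\tau$ the reflection in it. Then $f\tau=\tau f$, and the critical points of $f$ form at most $n$ pairs $\{c,\tau c\}$.

Suppose $g_1=\mathrm{id},g_2,\dots,g_{n+1}\in\operatorname{Cent}(f)$ lie in distinct cosets. Extend them to an annulus $U\supset\mathbb T$, and form the continuation surface with $K=\mathbb T$ and $f_i=f$. Identify $U$ with $\iota(U)$, so that $F=f$ and $\pi_i=g_i$ near $\mathbb T$. By Lemma 5.1, $\mathbb T$ meets $J(f)$.

In case (R), $f$ is not Lattès by (Q4), so $S=\hat{\mathbb C}$ by the proof of Theorem D.

In case (T), the map $\pi_1:S\to X$ is the identity on $\mathbb T$. So $S$ is neither compact nor simply connected. By Lemma 2.1, $S$ is a cylinder and $F$ is not an automorphism. The curve $\mathbb T$ generates the fundamental group of $S$.

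**Step 1. If $\beta:[0,1)\to S$ is a path and $F\beta(t)$ converges in $S$ as $t\to1$, then so does $\beta(t)$.**

This is clear in case (R). In case (T), we first check the same property for $f$.

As $\operatorname{Im}z\to\pm\infty$, we have $|f'(z)|\to\infty$ and, for the lift of $f$,
$$\frac{f(z+t)-f(z)}{f'(z)}\longrightarrow\frac{e^{\mp2\pi int}-1}{\mp2\pi in}$$
locally uniformly in $t$. So for large $|\operatorname{Im}z|$, the lift maps a small neighbourhood of $z$ conformally onto the disc of radius $1$ about $f(z)$. Consequently, every component of the preimage of a disc of radius $1/4$ is relatively compact in $X$. A path whose $f$-image converges therefore has a non-empty compact connected cluster set inside a discrete fibre, and it converges.

Now suppose $F\beta(t)\to w$. Applying the above to each coordinate, we see that the centres of $\beta(t)$ converge to a point $x\in\mathbf X$. Let $W$ be a small representative of the branch $w$. For $t$ near $1$, $\beta(t)$ is a branch of the analytic curve $\mathbf f^{-1}(W)$. The branches of this curve centred near $x$ form finitely many disjoint chart discs, one for each irreducible component at $x$. The path eventually stays in one of these discs and converges to its centre. This proves Step 1.

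By induction, each $F^j$ has the same property. Path lifting then shows that $F^j$ is a covering over every domain free of its critical values.

**Step 2. Let $\mathcal P=\{F^j(c):j\ge1,\ c\text{ critical for }F\}$. Then $\mathcal P\setminus\mathbb T$ accumulates at a point of $\mathbb T$.**

Suppose not. Choose a round annulus $A$ with $\mathbb T\subset A\subset U$ such that the two components $A^\pm$ of $A\setminus\mathbb T$ miss $\mathcal P$.

Each $F^j$ is a covering over $A^\pm$. The local inverse $f^{-j}$ is a section of this covering over a thin essential subannulus, so it extends to a section over $A^\pm$. We obtain univalent maps $\psi_j:A\to S$ with $F^j\psi_j=\mathrm{id}$ and $\psi_j=f^{-j}$ on $\mathbb T$.

Regard $S$ as a subset of $\hat{\mathbb C}$. We may assume that all the $\psi_j$ omit the same two values. In case (T) this holds because $S\cong\mathbb C^*$. In case (R), $F$ has infinitely many periodic points, and only finitely many of them lie on $\mathbb T$. So we can shrink $A$ to avoid a finite forward-invariant set with at least two points, and the $\psi_j$ omit this set.

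Univalent functions omitting two given values form a normal family. By equicontinuity, the $\psi_j$ map a thinner annulus into $U$. Lemma 5.1 now linearises $f^{-1}$, a contradiction.

**Step 3. There is a single $k$ for which Lemma 3.1 applies to every critical point of $F$ in case (T), and to every non-preperiodic critical point of $F$ in case (R).**

In case (R) there are finitely many critical points, and we argue as in the proof of Theorem A.

In case (T), identify $S$ with $\mathbb C/\mathbb Z$ so that $F$ and the $\pi_i$ lift to entire functions commuting with $z\mapsto z+1$. For each $i$, a suitable lift of $f$ satisfies $\pi_iF=f\pi_i$. Write $M(r,\cdot)$ for the maximum modulus and $\exp_j$ for the $j$-th iterate of $\exp$.

The periodic function $F(z)-z$ is non-constant. A non-zero Fourier coefficient of non-zero index gives $M(r,F)\ge\delta e^{2\pi r}$ for some $\delta>0$ and all large $r$.

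Pólya's inequality [H, Ch. 2; Cl] states that $M(r,gh)\ge M(\kappa M(r/2,h),g)$ for entire $g,h$ with $h(0)=0$, where $\kappa>0$ is an absolute constant. Applying it with inner function $F-F(0)$, we obtain $r_0$ such that
$$M(r,gF)\ge M(e^r,g)\qquad\text{for all }r\ge r_0\text{ and all entire }g.\tag{3}$$

On the other hand, $M(r,f)\le e^{Cr}$ for large $r$, with $C\geq 1$. Since $2Ce^{Cr}\le e^{2Cr}$ for large $r$, induction gives $M(r,f^j)\le\exp_j(2Cr)$ for all $j$ and all large $r$. Together with (3), this yields an integer $s$ such that, for all $i$ and $j$,
$$M(\exp_j r_0,\pi_i)\le M(r_0,\pi_iF^j)=M(r_0,f^j\pi_i)\le\exp_{j+s}r_0 .$$
Hence $M(r,\pi_i)\le\exp_{s+1}r$ for $r\ge r_0$. By Cauchy's estimate, $T(r,\pi_i')\le\exp_s(r+1)$.

Put $k=s+2$. By (3), for large $r$,
$$T(r,F^k)\ge\tfrac13\log M(r/2,F^k)\ge\tfrac13\exp_{s+1}(r/2).$$
So $T(r,\pi_i')=o(T(r,F^k))$.

Suppose that, for some point of $S$ with lift $w\in\mathbb C$, every $F^k$-preimage is critical for some $\pi_i$. Apply Nevanlinna's second main theorem to $F^k$ and the values $w,w+1,\infty$. Outside a set of $r$ of finite measure,
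$$(1-o(1))T(r,F^k)\le\overline N(r,w,F^k)+\overline N(r,w+1,F^k)\le\sum_iT(r,\pi_i')+O(1).$$
This is a contradiction, and Step 3 follows.

**Step 4. Conclusion.**

By Step 2, there are distinct points $w_\nu\in\mathcal P\setminus\mathbb T$ converging to a point of $\mathbb T$. In case (R), discard the finitely many that lie on preperiodic critical orbits.

Write $w_\nu=F^j(c)$ with $c$ critical. Step 3 and Lemma 3.1 give $\pi_i(c)=f^{a_i}(c_i)$ with $0\le a_i\le k$. Two of the $n+1$ critical points $c_i$ belong to the same pair. So $c_i=\tau^\varepsilon c_l$ for some $i\ne l$ and $\varepsilon\in\{0,1\}$, and
$$f^{a_l}\pi_i(w_\nu)=\tau^\varepsilon f^{a_i}\pi_l(w_\nu).$$
The data $(i,l,a_i,a_l,\varepsilon)$ take finitely many values. Passing to a subsequence, we may assume they do not depend on $\nu$.

Near $\mathbb T$, the maps $f^{a_l}\pi_i$ and $f^{a_i}\pi_l$ are $f^{a_l}g_i$ and $f^{a_i}g_l$. Both preserve each side of $\mathbb T$. Since $w_\nu\notin\mathbb T$, this forces $\varepsilon=0$. The identity theorem gives $f^{a_l}g_i=f^{a_i}g_l$, contrary to the choice of the $g_i$. ∎

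## 6. Invariant analytic curves

For $u\in\mathbb C(z)$, write $\bar u(z)=\overline{u(\bar z)}$.

### Proof of Theorem F(1)

Let $s$ be the Schwarz reflection in $\gamma$. The antiholomorphic maps $sf$ and $fs$ agree on $\gamma$, and hence near $\gamma$. So $h(z)=\overline{s(z)}$ satisfies $hf=\bar fh$. Apply Theorem D to $f$ and $\bar f$, with $K=\gamma$. The continuation surface $S$ is a sphere.

The involution $(x,y)\mapsto(\bar y,\bar x)$ commutes with $f\times\bar f$ and fixes each branch in $\iota(\gamma)$. It therefore induces an anticonformal involution $\sigma$ of $S$ that commutes with $F$ and fixes $\iota(\gamma)$ pointwise.

Choose the coordinate on $S$ so that $\sigma(z)=\bar z$, and put $R=\pi_1$. Then $\iota(\gamma)=\hat{\mathbb R}$, $F\in\mathbb R(z)$ and $\pi_2=\bar R$. Since $R\iota=\mathrm{id}$, the assertion follows. ∎

By (2), we also have $\mathbb C(R,\bar R)=\mathbb C(z)$.

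### Proof of Theorem F(2)

**Special maps.** Suppose $f$ is special. By (Q4), we may take $f=z^{\pm d}$ or $f=\pm T_d$, and $\gamma$ contains an exceptional point. Use the local coordinate $t$ at that point given by $z=t^{\pm1}$ or $z=t+1/t$, respectively.

In this coordinate $f^2$ is $\pm t^{d^2}$, and it commutes with $s$. Uniqueness of Böttcher coordinates gives $s(t)=\omega\bar t$ with $|\omega|=1$. So $\gamma$ is locally a line through $t=0$. By analytic continuation, $\gamma$ contains the image of that whole line.

This image is either contained in a line, or is a hyperbola. A hyperbola crosses itself at $\infty$, so it cannot lie in $\gamma$. Thus $\gamma$ is a round circle in $\hat{\mathbb C}$.

From now on $f$ is not special, $d=\deg f$, and $F,R$ are as in part (1). We show that $\deg R=1$.

**Step 1. The semiconjugacy is primitive.**

Write $\mathbb C(R,F)=\mathbb C(u)$. Since $F$ is real and injective on $\hat{\mathbb R}$, (Q6) lets us take $u\in\mathbb R(z)$. Then $\bar R\in\mathbb C(u)$ as well, so $\mathbb C(u)=\mathbb C(z)$.

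**Step 2. A common Galois cover for $R$ and $\bar R$.**

The use of Galois closures of primitive semiconjugacies goes back to Pakovich [P1].

Put $L=\mathbb C(z)$, $L_0=\mathbb C(R)$ and $L_1=\mathbb C(\bar R)$. Extend the embedding $\phi:u\mapsto u\circ F$ of $L$ to an automorphism of an algebraic closure $\Omega$. Then $\phi(L_i)\subset L_i$, and Step 1 gives $L=L_i\cdot\phi(L)$ for $i=0,1$.

Call a finite extension $M\subset\Omega$ of $L$ *stable* if $M=L\cdot\phi(M)$. For either $i$, this is equivalent to $M=L_i\cdot\phi(M)$. The field $L$ is stable, and so is a compositum of two stable fields.

The Galois closure $M'$ over $L_i$ of a stable field $M$ is also stable. Indeed, $L_i\cdot\phi(M')$ is Galois over $L_i$ and contains $M$, so it contains $M'$. Its degree over $L_i$ is at most $[\phi(M'):\phi(L_i)]=[M':L_i]$, so it equals $M'$.

Let $M$ be stable and Galois over $L_i$, with group $H$. It is the function field of a compact Riemann surface $Y$, and $\phi$ induces a map $\tilde F:Y\to Y$ of degree $d$ lifting $F$. By Riemann–Hurwitz, $Y$ has genus at most one. Since $f$ is not Lattès, $Y$ is a sphere.

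Restriction from $H$ to $\operatorname{Gal}(\phi(M)/\phi(L_i))\cong H$ is injective, because $M=L_i\cdot\phi(M)$. Thus there is an automorphism $\eta$ of $H$ with
$$\tilde F\circ h=\eta(h)\circ\tilde F\qquad(h\in H).\tag{4}$$
In particular, the set of critical points and the set of critical values of $\tilde F$ are $H$-invariant.

Suppose $|H|>\max(60,4d-4)$. Then $H$ is cyclic or dihedral, and contains a rotation of order greater than $2d-2$. Both sets lie among the two fixed points of this rotation. So $\tilde F$ is conjugate to $z^{\pm d}$, and $f$ is special, a contradiction.

Stable fields therefore have bounded degree, and there is a largest one. Denote it by $M$, with surface $Y$ and map $\tilde F$. It is Galois over $L_0$, $L_1$ and $L$. Call the respective groups $H_0$, $H_1$ and $D$, so that $D\subset H_0\cap H_1$. Let $q:Y\to S$ be the quotient by $D$.

**Step 3. A finite group of isometries.**

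Extend $u\mapsto\bar u$ to an automorphism $\chi$ of $\Omega$. The maps $\chi\phi$ and $\phi\chi$ agree on $L$, and $M/L$ is normal. So $\chi\phi(M)=\phi\chi(M)$. Hence $\chi(M)$ is stable, and $\chi(M)=M$ by maximality.

Thus $\sigma$ lifts to an anticonformal automorphism $\tilde\sigma$ of $Y$. Conjugation by $\tilde\sigma$ exchanges $H_0$ and $H_1$, and $\tilde\sigma^2\in D$.

By (4), all elements of $H_0$ and $H_1$ commute with a fixed iterate of $\tilde F$. The Möbius maps commuting with a rational map of degree at least two form a finite group. So $\langle H_0,H_1\rangle$ is finite, and hence so is $\Gamma=\langle H_0,H_1,\tilde\sigma\rangle$. Choose a round metric on $Y$ for which $\Gamma\subset O(3)$.

**Step 4. Conclusion.**

Let $y\in q^{-1}(\hat{\mathbb R})$. Since $D$ is transitive on the fibres of $q$, some lift of $\sigma$ in $D\tilde\sigma$ fixes $y$. An orientation-reversing isometry of the sphere with a fixed point is a reflection. Its mirror is a great circle through $y$, contained in $q^{-1}(\hat{\mathbb R})$.

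So $q^{-1}(\hat{\mathbb R})$ is a union of great circles. Since $Rq$ is the quotient by $H_0$, the same holds for
$$(Rq)^{-1}(\gamma)=H_0\cdot q^{-1}(\hat{\mathbb R}).$$
Any two great circles meet, so this set is connected. Its image $R^{-1}(\gamma)$ under $q$ is then connected too.

But $R^{-1}(\gamma)\cap\iota(U)=\hat{\mathbb R}$, so $\hat{\mathbb R}$ is open and closed in $R^{-1}(\gamma)$. Therefore $R^{-1}(\gamma)=\hat{\mathbb R}$. Each point of $\gamma$ thus has a single, simple preimage. Hence $\deg R=1$, and $\gamma$ is a round circle. ∎

## 7. Entire maps

### Proof of Theorem C

We adapt to the continuation surface the idea behind Baker's countability theorem for permutable entire functions [Ba].

Let $K$ be the fixed point or the circle. It meets $J(f)$; for the circle this is Lemma 5.1. The map $f$ has countably many periodic points. Fix a Koenigs linearising coordinate $\kappa_x$ at each repelling periodic point $x$.

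Let $g$ be in the centraliser, and form the continuation surface $S\subset\mathcal B$ of $(\mathrm{id},g)$, with $f_1=f_2=f$. It is not compact, since it maps non-constantly to $\mathbb C$ or $\mathbb C/\mathbb Z$. By Lemma 2.1, it is a plane or cylinder and $F$ is not injective.

By (Q7), $F$ has a repelling periodic point $w$ which is critical for neither $\pi_1$ nor $\pi_2$. Then $x=\pi_1(w)$ and $y=\pi_2(w)$ are repelling periodic points of $f$. Both $\kappa_x\pi_1$ and $\kappa_y\pi_2$ linearise the return map at $w$. Hence, for some $c\ne0$,
$$\kappa_y\pi_2=c\,\kappa_x\pi_1\quad\text{near }w.$$
Evaluate this at another periodic point of $F$ close to $w$. We get $c=\kappa_y(y')/\kappa_x(x')$, where $x'$ and $y'$ are periodic points of $f$.

The branch $w$ is determined by $(x,y,c)$, so it belongs to a countable set that depends only on $f$. Thus only countably many components $S$ of $\mathcal B$ occur as $g$ varies.

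Finally, fix $z_0\in K$. The map $g$ is determined by its branch at $z_0$. This branch lies in $S\cap\pi_1^{-1}(z_0)$, which is discrete and hence countable. ∎
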